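\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}
\title[The Isomorphism Conjecture for Graph Algebras]{A Proof of the Isomorphism and Morita Equivalence Conjectures for Graph Algebras}
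\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{16S88, 46L35, 46L55}
\keywords{graph, Leavitt path algebra, graph $C^*$-algebra, Morita equivalence, classification, Rokhlin property}

\begin{abstract}
Let $E$ and $F$ be arbitrary countable graphs and let $K$ be any field. We prove that if the Leavitt path algebras $L_K(E)$ and $L_K(F)$ are isomorphic as rings, then $C^*(E)$ and $C^*(F)$ are $*$-isomorphic, and that the corresponding statement holds for Morita equivalence. The case $K=\C$ settles two conjectures of Abrams and Tomforde. The proof classifies all graph $C^*$-algebras up to stable isomorphism in terms of integer matrices, and shows that homotopy equivalent graph $C^*$-algebras are isomorphic. We also show by an example that the converses of both conjectures are false.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A directed graph $E$ determines a system of generators and relations. Read in the category of $C^*$-algebras, the system defines the graph $C^*$-algebra $C^*(E)$; read in the category of algebras over a field $K$, it defines the Leavitt path algebra $L_K(E)$. Although $L_\C(E)$ is dense in $C^*(E)$, a ring isomorphism between two complex Leavitt path algebras need not be linear, $*$-preserving, or bounded, so it need not pass to the completions. Abrams and Tomforde \cite{AT} nevertheless proposed the Isomorphism Conjecture for Graph Algebras, that \emph{the ring $L_\C(E)$ determines $C^*(E)$ up to $*$-isomorphism}, and the Morita Equivalence Conjecture for Graph Algebras, that \emph{the Morita equivalence class of $L_\C(E)$ determines $C^*(E)$ up to strong Morita equivalence}.

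They proved both conjectures for graphs without cycles, and for row-finite graphs whose algebras are simple. Ruiz and Tomforde \cite{RT} treated further classes by means of ideal-related $K$-theory. Eilers, Restorff, Ruiz, and S{\o}rensen then obtained both conjectures for graphs with finitely many vertices, as a consequence of their classification of unital graph $C^*$-algebras (see \cite{ERRS1} and \cite[Theorem~14.7]{ERRS2}). For graphs with infinitely many vertices no general classification has been available. The closest result is due to Bentmann and Meyer \cite{BM}, who classify graph $C^*$-algebras up to stable, ideal-preserving homotopy equivalence. In the purely infinite case they deduce stable isomorphism from Kirchberg's theorem. As they explain, what is missing in general is a uniqueness theorem strong enough for Elliott's intertwining argument.

In this article we supply such a uniqueness theorem, and we use it to prove both conjectures for all countable graphs and all coefficient fields.

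\begin{theorem*}
Let $E$ and $F$ be countable graphs, and let $K$ and $K'$ be fields.
\begin{enumerate}
\item If $L_K(E)$ and $L_{K'}(F)$ are Morita equivalent, then $C^*(E)$ and $C^*(F)$ are strongly Morita equivalent.
\item If $L_K(E)\cong L_{K'}(F)$ (as rings), then $C^*(E)\cong C^*(F)$ (as $*$-algebras).
\item If $C^*(E)$ and $C^*(F)$ are homotopy equivalent, then $C^*(E)\cong C^*(F)$ (as $*$-algebras).
\end{enumerate}
The converses of \textup{(1)} and \textup{(2)} fail over every field.
\end{theorem*}

The graphs may have sinks, infinite emitters, and cycles without exits, and the algebras may have infinitely many ideals. What passes from the ring to the $C^*$-algebra is the two-term complex given by the matrix $I-A_E^t$, up to a kind of chain homotopy equivalence that respects positivity and supports. We show that this is a complete invariant for stable isomorphism (Corollary~\ref{classification}).

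Several of our tools come from earlier work. The description of homomorphisms out of $C^*(E)$ by one unitary for each vertex, and the resulting equation for approximate unitary equivalence, appear in \cite{BM}. The $C^*$-algebraic parts of Sections~\ref{prelim}--\ref{chain-sec} and the existence half of Theorem~\ref{lifting} run parallel to that paper, although we do not rely on its results. The idea of discarding the scalar part of algebraic $K_1$ is present in \cite{AT,RT,ERRS1,AHL}. The use of Rokhlin towers to solve the equation $u\approx w\lambda(w)^*$ is R{\o}rdam's \cite{Ror1,Ror2}, and our towers are built by the method of Kishimoto \cite{Kis} and Holton \cite{Hol}. The main new point is that this equation can be solved on each strongly connected piece of a graph, including a single cycle with exits, without disturbing the pieces below it and without any assumption of pure infiniteness or real rank zero.

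The sections are arranged as follows. Section~\ref{prelim} collects background. In Section~\ref{index-sec} we attach an index to isomorphisms of projective modules, and show that it takes the same values for $L_K(E)$ as for $C^*(E)$. In Section~\ref{chain-sec} we use the index to turn a Morita equivalence into a chain equivalence. Section~\ref{tower-sec} constructs Rokhlin towers, and Section~\ref{unique-sec} contains the uniqueness theorem. In Section~\ref{lift-sec} we lift chain equivalences to isomorphisms. The conjectures are proved in Section~\ref{conj-sec}, and their converses are disproved in Section~\ref{converse-sec}.

\bigskip

\noindent\textbf{Notation and Conventions:} All graphs are countable, and $0\in\N$. Homomorphisms between $C^*$-algebras are linear and $*$-preserving. We write $\K$ for the compact operators on $\ell^2(\N)$. For a unital $C^*$-algebra $D$, we write $U(D)$ for its unitary group and $U_0(D)$ for the identity component of $U(D)$. An endomorphism of a $C^*$-algebra is \emph{approximately inner} if it is a pointwise norm limit of maps $\Ad W$ with $W$ unitary in the unitization. The symbol $K_1$ means algebraic $K_1$ for Leavitt path algebras and topological $K_1$ for $C^*$-algebras.

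\section{Preliminaries on graph algebras}\label{prelim}

Let $E=(E^0,E^1,r,s)$ be a graph. By a \emph{graph algebra} of $E$ we mean either $L_K(E)$ or $C^*(E)$, with the conventions of \cite{AT}. In both cases we call the generators $p_v$, $s_e$, $s_e^*$. Thus the $p_v$ are orthogonal idempotents, $p_{s(e)}s_e=s_e=s_ep_{r(e)}$, $s_e^*s_f=\delta_{e,f}p_{r(e)}$, and
\begin{equation}\label{CK}
p_v=\sum_{s(e)=v}s_es_e^*\qquad\text{whenever }0<|s^{-1}(v)|<\infty .
\end{equation}
We call $E$ \emph{regular} if it is row-finite and has no sinks.

For a ring $R$, let $\PP(R)$ be the additive category whose objects are the idempotent matrices over $R$ and whose morphisms $p\to q$ are the matrices $x=qxp$. Let $\V(R)$ be its monoid of isomorphism classes. When $R$ is a $C^*$-algebra we use only projections as objects, and an \emph{isomorphism} $x:p\to q$ always satisfies $x^*x=p$ and $xx^*=q$. This convention does not change $\V(R)$. Morita equivalent Leavitt path algebras have isomorphic rings of finite matrices \cite[Corollary~9.11]{AT}, and hence additively equivalent categories $\PP$.

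\begin{remark}\label{regularize}
Given a graph $E$, desingularize it by adding tails, and then attach an infinite head to every vertex. The result is a regular graph $\widetilde E$ with $E^0\subseteq\widetilde E^0$. By \cite[Theorem~2.11]{DT}, \cite[\S5]{AAP}, and \cite[Proposition~9.8]{AT}, each graph algebra of $E$ is identified, vertex for vertex, with the full corner determined by $E^0$ in the corresponding graph algebra of $\widetilde E$, and $C^*(\widetilde E)$ is stable. In particular, the inclusion induces an equivalence $\PP(L_K(E))\to\PP(L_K(\widetilde E))$, and $C^*(\widetilde E)\cong C^*(E)\otimes\K$ by \cite{Bro}.
\end{remark}

For the rest of this section $E$ is row-finite. Let $\N E^0\subseteq\Z E^0$ be the free abelian monoid and the free abelian group on $E^0$. If $v$ is not a sink, put $Tv=\sum_{s(e)=v}r(e)$. The \emph{graph monoid} $M_E$ is the quotient of $\N E^0$ by the relations $v=Tv$. A set $H\subseteq E^0$ is \emph{saturated hereditary} if, for each $v$ that is not a sink, $v\in H$ exactly when $\supp Tv\subseteq H$. For $a\in\N E^0$, let $H(a)$ be the smallest saturated hereditary set containing $\supp a$, and let $p_a$ be a diagonal matrix in which each $p_v$ occurs $a_v$ times.

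\begin{theorem}[{\cite[Theorems~3.5, 6.3, 7.1, and \S5]{AMP}}]\label{AMP-thm}
Let $R$ be a graph algebra of a row-finite graph $E$.
\begin{enumerate}
\item The map $a\mapsto[p_a]$ induces an isomorphism $M_E\cong\V(R)$.
\item $M_E$ is separative: if $a+c=b+c$, and $c\le ka$ and $c\le kb$ for some $k$, then $a=b$.
\item A vertex $v$ lies in $H(a)$ if and only if $v\le ka$ in $M_E$ for some $k$.
\end{enumerate}
\end{theorem}

Here $x\le y$ means that $y=x+z$ for some $z$. We identify $M_E$ with $\V(R)$ from now on.

For a saturated hereditary set $H$, let $I_H$ be the closed span in $C^*(E)$ of the elements $s_\gamma s_\delta^*$ with $r(\gamma)=r(\delta)\in H$. By \cite[Theorem~4.1]{BPRS}, $H\mapsto I_H$ is a lattice isomorphism onto the gauge-invariant ideals, and for $H'\subseteq H$ the $C^*$-algebra of the subgraph induced on $H\setminus H'$ is a full corner of $I_H/I_{H'}$. By Theorem~\ref{AMP-thm}, the gauge-invariant ideals are exactly the ideals generated by projections.

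\begin{definition}
A cycle $\mu$ is \emph{isolated} if there is no path from the range of an exit of $\mu$ back to $\mu$. We identify cycles that differ by rotation, and we fix a base point $v=s(\mu)$ on each isolated cycle. Put $I_\mu=I_{H(v)}$ and $I_\mu^-=I_{H^-}$, where $H^-$ is the saturated hereditary set of those vertices in $H(v)$ from which there is no path to $v$.
\end{definition}

\begin{lemma}\label{cycle-lem}
Let $\mu$ be an isolated cycle with base point $v$.
\begin{enumerate}
\item $I_\mu^-$ is the largest gauge-invariant ideal properly contained in $I_\mu$, and $I_\mu$ determines $\mu$.
\item $p_v(I_\mu/I_\mu^-)p_v\cong C(\T)$, with $s_\mu$ corresponding to the identity function.
\item The projections $p_v-s_\mu^ns_\mu^{*n}$ form an approximate unit for $p_vI_\mu^-p_v$.
\end{enumerate}
\end{lemma}

\begin{proof}
A hereditary set that meets $H(v)\setminus H^-$ contains $v$. This gives the first part of (1). It also shows that two isolated cycles with the same ideal are connected in both directions, and so are equal. A path $\gamma$ starting at $v$ either runs along $\mu$ or takes an exit. In the second case $r(\gamma)\in H^-$, and $s_\mu^{*n}s_\gamma=0$ for large $n$. By \eqref{CK}, $p_v-s_\mu^ns_\mu^{*n}$ is a finite sum of projections $s_\gamma s_\gamma^*$ with $\gamma$ of this second kind. This proves (3), and shows that the corner in (2) is generated by the image of $s_\mu$, which is unitary. The corner is nonzero, and the gauge action shows that the spectrum of this unitary is all of $\T$.
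\end{proof}

\begin{lemma}\label{subquotient-lem}
Let $I'\subsetneq I$ be gauge-invariant ideals of $C^*(E)$ with no gauge-invariant ideal strictly between them. Then one of the following holds: $I/I'$ is a simple AF-algebra; $I/I'$ is purely infinite and simple; or $I/I'$ is Morita equivalent to $C(\T)$ and $p_{s(\mu)}\in I\setminus I'$ for some isolated cycle $\mu$.
\end{lemma}

\begin{proof}
Write $I=I_H$ and $I'=I_{H'}$. The graph induced on $H\setminus H'$ has no nontrivial saturated hereditary subsets. If all its cycles have exits, its $C^*$-algebra is simple, and is AF or purely infinite \cite[\S5]{BPRS}. A cycle without exits in this graph is isolated in $E$, and its base point gives a full corner of $I/I'$ isomorphic to $C(\T)$.
\end{proof}

\begin{lemma}\label{K1-inj}
Let $A=C^*(E)$, let $p\in M_k(A)$ be a projection, and let $u\in U(pM_k(A)p)$. If $[u]=0$ in $K_1(A)$, then $u\in U_0(pM_k(A)p)$.
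\end{lemma}

\begin{proof}
We may assume that $p=p_a$. A subgraph is \emph{complete} if each of its vertices emits either none or all of the edges that it emits in $E$. Since $A$ is the direct limit of the algebras of the finite complete subgraphs \cite[\S3]{AMP}, continuity of $K_1$ allows us to assume that $E$ is finite. We use induction on the size of $H=H(a)$, the case $H=\emptyset$ being trivial.

The group $K_0(A/I_H)$ is generated by vertex projections, and these lift to $A$. Hence $K_1(I_H)\to K_1(A)$ is injective. As $D=pM_k(A)p$ is a full corner of $M_k(I_H)$, it follows that $[u]=0$ in $K_1(D)$. Let $H'$ be a maximal proper saturated hereditary subset of $H$, and put $J=pM_k(I_{H'})p$. By Lemma~\ref{subquotient-lem}, $D/J$ is AF, purely infinite simple, or of the form $M_n(C(\T))$. In each case $U(D/J)/U_0(D/J)\to K_1(D/J)$ is injective (see \cite{Cun} for the second). After multiplying $u$ by an element of $U_0(D)$, we may therefore assume that $u\in p+J$.

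The ideal $J$ has an approximate unit of projections: replace each diagonal entry $p_v$ of $p$ by $\sum s_\gamma s_\gamma^*$, where $\gamma$ runs over the paths from $v$ of length at most $n$ that meet $H'$ at their last vertex and nowhere else. Thus $u$ is homotopic to $u'+(p-q)$ for a projection $q\in J$ and a unitary $u'\in qDq$. Now $[u']=0$ in $K_1(A)$, and $q$ is equivalent to some $p_b$ with $H(b)\subseteq H'$. By induction $u'\in U_0(qDq)$.
\end{proof}

\section{The index of an isomorphism}\label{index-sec}

In this section $E$ is a regular graph and $R$ is a graph algebra of $E$. Extend $T$ linearly to $\Z E^0$ and put $\partial=1-T$. In terms of the vertex matrix, $\partial=I-A_E^t$.

Omitting relation \eqref{CK} gives the Cohn algebra (respectively, the Toeplitz algebra) $\widehat R$ and an extension
\[
0\longrightarrow J\longrightarrow\widehat R\longrightarrow R\longrightarrow0,
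\]
where $J$ is generated by the idempotents $q_v=\hat p_v-\sum_{s(e)=v}\hat s_e\hat s_e^*$. We recall its structure from \cite[\S1.5]{AAS} and \cite[\S3]{MT}. For $w\in E^0$, let $X_w$ be the vector space (respectively, Hilbert space) with basis the paths ending at $w$. The algebra $\widehat R$ acts on $X_w$, with $\hat s_e$ adding the edge $e$ to the front of a path. These actions identify $J$ with the direct sum over $w$ of the finite matrices (respectively, the compact operators) on $X_w$, and $q_w$ with the projection onto the trivial path $w$. Thus $K_0(J)=\Z E^0$.

Moreover, $\widehat R$ is itself a graph algebra of a row-finite graph, whose regular vertices are the $\hat p_v-q_v$ and whose sinks are the $q_v$. The matrix computing its $K$-theory is the injective map $n\mapsto(n-Tn,-Tn)$. The $K$-theory exact sequences of \cite[Theorem~3.2]{RS} and \cite[Theorem~7.6]{ABC} therefore give the following (compare \cite[Theorem~4.2]{CM}). The group $K_0(\widehat R)$ is $\Z E^0$, with $[\hat p_v]=v$ and $[q_v]=\partial v$. The group $K_1(\widehat R)$ is zero in the $C^*$-case, and in the algebraic case it is generated by the nonzero scalar multiples of the idempotents $\hat p_v-q_v$ and $q_v$.

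\begin{definition}
Let $a,b\in\N E^0$ and let $x:p_a\to p_b$ be an isomorphism. Lift $x$ to a morphism $\hat x:\hat p_a\to\hat p_b$. In the representation on $X_w$ this becomes a Fredholm operator $\hat x_w$ from the range of $\hat p_a$ to the range of $\hat p_b$, which is invertible for all but finitely many $w$. We define
\[
\ind x=\sum_{w\in E^0}\big(\dim\ker\hat x_w-\dim\operatorname{coker}\hat x_w\big)\,w\in\Z E^0 .
\]
\end{definition}

The index does not depend on the lift, and it is additive under composition and direct sums. It vanishes on permutations of the summands, so the order of the entries of $p_a$ is immaterial. On automorphisms it is, up to sign, the connecting map $K_1(R)\to K_0(J)$. Exactness gives the next lemma.

\begin{lemma}\label{index-kernel}
Let $x$ be an automorphism of $p_a$. Then $\partial\ind x=0$. If $\ind x=0$, then the class of $x$ in $K_1(R)$ is zero when $R=C^*(E)$, and is a sum of classes $[\kappa p_v]$ with $\kappa\in K^\times$ when $R=L_K(E)$.
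\end{lemma}

The column $c_v=(s_e^*)_{s(e)=v}$ is an isomorphism $p_v\to p_{Tv}$. Its obvious lift is surjective, and its kernel is spanned by the trivial path $v$, so $\ind c_v=v$. We call an isomorphism \emph{elementary} if it is a composite of permutations and maps $p_a\oplus c_v^{\pm1}$. By Theorem~\ref{AMP-thm}(1), if $p_a$ and $p_b$ are isomorphic then there is an elementary isomorphism between them.

\begin{definition}
For $a,b\in\N E^0$ and $n\in\Z E^0$, we say that $n$ is an \emph{arrow} from $a$ to $b$, and write $n:a\to b$, if
\[
a-b=\partial n\qquad\text{and}\qquad\supp n\subseteq H(a)=H(b).
\]
\end{definition}

\begin{proposition}\label{arrows}
The index of any isomorphism $p_a\to p_b$ is an arrow $a\to b$. Conversely, every arrow $a\to b$ is the index of an elementary isomorphism $p_a\to p_b$.
\end{proposition}

\begin{proof}
Let $x:p_a\to p_b$ be an isomorphism. Then $H(a)=H(b)$ by Theorem~\ref{AMP-thm}. For $w$ outside this set, $\hat x_w$ acts between zero spaces. The equation $a-b=\partial\ind x$ holds for elementary isomorphisms and for automorphisms, and $x$ is a composite of one of each.

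For the converse, let $\widehat M$ be the abelian monoid with generators $v,v'$ for $v\in E^0$ and relations $v=Tv+v'$. It is the graph monoid of the graph obtained by attaching a new sink to each vertex of $E$, so it is separative. Extend $v\mapsto v'$ additively. Given $n:a\to b$, write $n=n_+-n_-$ with $n_\pm\in\N E^0$ of disjoint support, and put $c=Tn_++Tn_-$. In $\N E^0$ we have $a+n_-+Tn_+=b+n_++Tn_-$, and therefore
\[
a+n_-'+c=b+n_+'+c\qquad\text{in }\widehat M .
\]
Since $\supp c\subseteq H(a)=H(b)$, there is $k\geq 1$ with $c\le ka$ and $c\le kb$ in $M_E$. Any finite chain of replacements $v\leftrightarrow Tv$ can be carried out in $\widehat M$ once enough primed letters have been added. So there is $m\in\N E^0$ with $c\le ka+m'$ and $c\le kb+m'$ in $\widehat M$. Separativity now gives
\[
a+(n_-+m)'=b+(n_++m)'\qquad\text{in }\widehat M .
\]
Choose a chain of replacements $v\leftrightarrow Tv+v'$ leading from the left side to the right side. Erasing the primed letters gives an elementary isomorphism $p_a\to p_b$. Its index counts the primed letters created minus those destroyed, and so equals $n_+-n_-$.
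\end{proof}

\section{Morita equivalences and chain equivalences}\label{chain-sec}

All graphs in this section are regular. We first define the relation between graphs that will serve as our invariant.

\begin{definition}
A \emph{chain map} $f:E\to F$ is a pair of group homomorphisms $f_0,f_1:\Z E^0\to\Z F^0$ such that $f_0(\N E^0)\subseteq\N F^0$ and $f_1v$ is an arrow $f_0v\to f_0Tv$ for every $v\in E^0$. In particular, $\partial f_1=f_0\partial$.

Chain maps $f,f':E\to F$ are \emph{homotopic}, written $f\simeq f'$, if there is a homomorphism $h:\Z E^0\to\Z F^0$ such that $f_1-f_1'=h\partial$ and $hv$ is an arrow $f_0v\to f_0'v$ for every $v\in E^0$. We call $f$ a \emph{chain equivalence} if there is a chain map $g:F\to E$ with $gf\simeq\mathrm{id}$ and $fg\simeq\mathrm{id}$.
\end{definition}

If $H\subseteq F^0$ is saturated hereditary, then so is $\{v:\supp f_0v\subseteq H\}$. It follows that $f$ carries an arrow $n:a\to b$ to an arrow $f_1n:f_0a\to f_0b$, so that chain maps can be composed. A homotopy $h$ from $f$ to $f'$ gives homotopies $g_1h$ from $gf$ to $gf'$ and $hk_0$ from $fk$ to $f'k$. Hence chain equivalence is an equivalence relation. By Proposition~\ref{arrows}, $f_0$ induces a homomorphism $f_*:M_E\to M_F$ that depends only on the homotopy class of $f$.

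A ring isomorphism need not preserve scalars. The following lemma is our substitute for linearity.

\begin{lemma}\label{scalars}
Let $\Gamma$ be the endomorphism ring of $p_a$ in $\PP(L_K(E))$, and let $z$ be a central element of $\Gamma$ such that $z$ and $z-1$ are invertible. Then $z$ is a $K$-linear combination of orthogonal idempotents with sum $1$.
\end{lemma}

\begin{proof}
The ring $\Gamma$ is $\Z$-graded, and it is semiprime because $L_K(E)$ is \cite[Proposition~2.3.1]{AAS}. So its center $Z$ is graded and reduced. Let $\mathfrak p$ be a minimal prime of $Z$. Then $\mathfrak p$ is graded, and every unit of the graded domain $Z/\mathfrak p$ is homogeneous. Since $z$ and $z-1$ are both units, the image of $z$ has degree zero. The minimal primes intersect in zero, so $z$ has degree zero. The degree zero part of $L_K(E)$, and hence that of $\Gamma$, is a directed union of finite products of matrix algebras over $K$ \cite[\S2.1]{AAS}. The element $z$ is central in one of these products, and the claim follows.
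\end{proof}

\begin{definition}
Let $R$ and $R'$ be graph algebras of $E$ and $F$. A functor $\Theta:\PP(R)\to\PP(R')$ is \emph{admissible} if either $R$ and $R'$ are Leavitt path algebras, over any two fields, and $\Theta$ is an additive equivalence; or $R$ and $R'$ are $C^*$-algebras and $\Theta$ is induced by a homomorphism.

A \emph{marking} of $\Theta$ is a choice, for each $v\in E^0$, of an element $f_0v\in\N F^0$ and an isomorphism $m_v:\Theta(p_v)\to p_{f_0v}$. Taking direct sums gives isomorphisms $m_a:\Theta(p_a)\to p_{f_0a}$, and we set
\[
f_1v=\ind\big(m_{Tv}\,\Theta(c_v)\,m_v^{-1}\big).
\]
We say that $f=(f_0,f_1)$ is \emph{associated} with $\Theta$.
\end{definition}

Markings exist by Theorem~\ref{AMP-thm}, and $f$ is a chain map by Proposition~\ref{arrows}. Clearly $f_*$ is the map that $\Theta$ induces on $\V$.

\begin{lemma}\label{natural}
With this notation, $\ind(m_b\Theta(x)m_a^{-1})=f_1(\ind x)$ for every isomorphism $x:p_a\to p_b$.
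\end{lemma}

\begin{proof}
Both sides are additive under composition and direct sums, and they agree on permutations and on each $c_v$. So they agree on elementary isomorphisms. By Proposition~\ref{arrows} it remains to treat an automorphism $x$ with $\ind x=0$. For automorphisms, the left side is an additive function of $[x]\in K_1(R)$. In the $C^*$-case, Lemma~\ref{index-kernel} finishes the proof.

In the algebraic case, that lemma reduces us to $x=\kappa p_v$ with $\kappa\ne0,1$. Since $\Theta$ is an equivalence, $z=m_v\Theta(x)m_v^{-1}$ satisfies the hypotheses of Lemma~\ref{scalars}. By Theorem~\ref{AMP-thm}, the $K_1$-class of $z$ is then a sum of classes $[\kappa'p_d]$ with $\kappa'$ a nonzero scalar and $d\in\N F^0$. Each $\kappa'p_d$ has an invertible lift, so $\ind z=0$.
\end{proof}

\begin{theorem}\label{invariance}
Let $E$ and $F$ be regular graphs. Suppose that $\Theta$ is an additive equivalence $\PP(L_K(E))\to\PP(L_{K'}(F))$, or that $\Theta$ is induced by a homotopy equivalence $C^*(E)\to C^*(F)$. Then every chain map associated with $\Theta$ is a chain equivalence.
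\end{theorem}

\begin{proof}
We make three observations. First, two chain maps associated with the same functor are homotopic: if $m$ and $m'$ are the markings, take $hv=\ind(m_v'm_v^{-1})$.

Second, suppose that $f$ and $g$ are associated with composable functors $\Theta$ and $\Xi$ through markings $m$ and $m'$. Lemma~\ref{natural}, applied to $\Xi$, shows that $gf$ is associated with $\Xi\Theta$ through the marking $m'_{f_0v}\Xi(m_v)$.

Third, naturally isomorphic functors have the same associated chain maps, since markings can be transported along the isomorphism. The same is true of homotopic homomorphisms. Indeed, along a homotopy $\phi_t$ a marking of $\phi_0$ extends to norm-continuous paths of isomorphisms $\phi_t(p_v)\to p_{f_0v}$, and the index is constant along such paths.

Now let $\Xi$ be a quasi-inverse or a homotopy inverse of $\Theta$. Since the identity chain map is associated with the identity functor, the three observations give $gf\simeq\mathrm{id}$ and $fg\simeq\mathrm{id}$.
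\end{proof}

\section{Rokhlin towers for primitive graphs}\label{tower-sec}

Let $G$ be a finite graph with vertex matrix $M$. We assume that $G$ is \emph{primitive}, meaning that some power of $M$ has strictly positive entries, and that $G$ is not a single loop. We need a form of the Rokhlin property for the shift of $G$ \cite{Kis,Hol}, and we include a proof of the precise version that we use.

For integers $i\le j$, let $\F_{[i,j]}$ be the finite-dimensional $C^*$-algebra with matrix units $e_{\gamma,\delta}$, where $\gamma$ and $\delta$ are paths of length $j-i+1$ with the same source and the same range. There are unital inclusions $\F_{[i,j]}\subseteq\F_{[i,j+1]}$ and $\F_{[i,j]}\subseteq\F_{[i-1,j]}$, given by $e_{\gamma,\delta}\mapsto\sum_ee_{\gamma e,\delta e}$ and $e_{\gamma,\delta}\mapsto\sum_ee_{e\gamma,e\delta}$ respectively. Let $\F$ be the union of these algebras, and let $\sigma$ be the automorphism of $\F$ that translates $\F_{[i,j]}$ onto $\F_{[i+1,j+1]}$.

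Let $\rho>1$ be the Perron eigenvalue of $M$. Choose positive left and right eigenvectors $\ell$ and $\ell'$ with $\sum_v\ell_v\ell'_v=1$. There is a $\sigma$-invariant tracial state $\tau$ on $\F$ with $\tau(e_{\gamma,\gamma})=\rho^{-|\gamma|}\ell_{s(\gamma)}\ell'_{r(\gamma)}$. The diagonal of $\F$ is the algebra of locally constant functions on the two-sided edge shift of $G$. On it, $\tau$ is given by the Parry measure, which is ergodic and has no atoms.

\begin{lemma}\label{comparison}
\textup{(1)} If $p,q\in\F$ are projections with $\tau(p)<\tau(q)$, then $p$ is equivalent in $\F$ to a subprojection of $q$.

\textup{(2)} For every $L\ge2$ there is a projection $f\in\F$ such that $\tau(f)>1/(L+1)$, the projections $f,\sigma(f),\dots,\sigma^{L-1}(f)$ are orthogonal, and $f$ is equivalent to $\sigma(f)$.
\end{lemma}

\begin{proof}
The simple summands of $\F_{[i,j]}$ are indexed by pairs of vertices, so the ranks of a projection $p\in\F_{[i,j]}$ form a matrix $X$. In $\F_{[i-k,j+k]}$ this matrix becomes $M^kXM^k$. By the Perron--Frobenius theorem, the $(v,w)$ entry of $\rho^{-2k}M^kXM^k$ converges to $\rho^{j-i+1}\tau(p)\ell'_v\ell_w$. This proves (1).

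For large $k$ there is a projection $g\in\F_{[1,k]}$ whose rank matrix is the identity. It has trace $\rho^{-k}$. It is equivalent to $\sigma(g)$, because both have rank matrix $M$ in $\F_{[1,k+1]}$.

By Rokhlin's lemma there is a Borel set of measure greater than $1/(L+1)$ with $L$ consecutive translates disjoint. Approximating it by a clopen set and removing the overlaps, we get a projection $p\in\F$ with $\tau(p)>1/(L+1)$ and with $p,\dots,\sigma^{L-1}(p)$ orthogonal. Choose $g$ as above with $\tau(g)<\tau(p)-1/(L+1)$. Let $f\le p$ be the sum of a maximal family of orthogonal projections equivalent to $g$. By (1) we have $\tau(p-f)\le\tau(g)$, and so $f$ has the required properties.
\end{proof}

The next lemma is Berg's technique \cite{Berg} for cutting a cycle out of a shift.

\begin{lemma}\label{berg}
Let $m>n\ge1$. Let $\xi_0,\dots,\xi_{m+n}$ be the standard basis of $\C^{m+n+1}$, and define $V\xi_j=\xi_{j+1}$ for $j<m+n$ and $V\xi_{m+n}=0$. There are a unitary $y$ with $\|y-1\|\le\pi/2n$ and an orthonormal basis $a_0,\dots,a_n,b_0,\dots,b_{m-1}$ such that $a_n=\xi_{m+n}$ and
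\[
yVa_j=a_{j+1}\ \ (j<n),\qquad yVb_j=b_{j+1}\ \ (j<m-1),\qquad yVb_{m-1}=-b_0 .
\]
\end{lemma}

\begin{proof}
Put $\theta=\pi/2n$. Let $y$ rotate each of the planes with ordered basis $(\xi_j,\xi_{m+j})$, $1\le j\le n$, through the angle $\theta$, and let it fix the other basis vectors. For $0\le j\le n$ set
\[
a_j=\cos(j\theta)\xi_j+\sin(j\theta)\xi_{m+j},\qquad b_j=\sin(j\theta)\xi_j-\cos(j\theta)\xi_{m+j},
\]
and for $n<j<m$ set $b_j=\xi_j$. The stated relations follow directly.
\end{proof}

For an automorphism $\beta$ of $\F$, a \emph{$\beta$-tower of height $N$} is a sequence of orthogonal projections $e_1,\dots,e_N$ with $\beta(e_j)=e_{j+1}$ for $j<N$.

\begin{proposition}\label{towers}
For every $n\ge1$ there are a unitary $y\in\F$ with $\|y-1\|\le2\pi/n$ and finitely many $(\Ad y\circ\sigma)$-towers, each of height greater than $n$, whose projections add up to $1$.
\end{proposition}

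\begin{proof}
We write $[\xi]$ for the projection onto a unit vector $\xi$. Put $m=(n+2)(2n+2)$ and $L=m+n+1$, and take $f$ from Lemma~\ref{comparison}. Choose a partial isometry $x$ from $f$ to $\sigma(f)$. Let $\chi:M_L(\C)\to\F$ be the homomorphism that sends the $(j+1,j)$ matrix unit to $\sigma^j(x)$ for $0\le j<L-1$. Then $\sigma(\chi[\xi])=\chi[V\xi]$ for every unit vector $\xi$ orthogonal to the last basis vector.

Apply Lemma~\ref{berg}, and call its unitary $y'$. Put $y_1=1+\chi(y'-1)$ and $\beta=\Ad y_1\circ\sigma$. Then $\beta$ permutes $\chi[b_0],\dots,\chi[b_{m-1}]$ cyclically. For $0\le j\le2n+1$, let $e_j$ be the sum of the $\chi[b_i]$ with $i\equiv j\pmod{2n+2}$. These projections form a $\beta$-tower, and $q=1-\sum_je_j$ is fixed by $\beta$. Furthermore,
\[
\tau(q)=1-m\tau(f)<(n+2)\tau(f)=\tau(e_0).
\]

It remains to absorb $q$. Choose $t\in\F$ with $t^*t=q$ and $tt^*\le e_0$. Put $t_j=\beta^j(t)$ for $0\le j\le2n+1$, and put $t_\bullet=q$. These partial isometries have initial projection $q$ and orthogonal ranges. So the $t_it_j^*$ are matrix units, and they define a homomorphism $\chi'$ from the operators on $\C\xi_\bullet\oplus\C^{2n+2}$ into $\F$. We have $\beta(\chi'[\xi])=\chi'[(1\oplus V)\xi]$ for unit vectors $\xi\perp\xi_{2n+1}$.

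Apply Lemma~\ref{berg} again, now with $n+1$ in place of $m$, to obtain a unitary $y''$ and a new basis $a_0,\dots,a_n,b_0,\dots,b_n$ of $\C^{2n+2}$. On the span $W$ of $\xi_\bullet,b_0,\dots,b_n$, the operator $1\oplus y''V$ is unitary. The arguments of its eigenvalues are $0$ and $(2j-1)\pi/(n+1)$ for $1\le j\le n+1$. These differ by at most $\pi/n$ from $0$ and $2\pi j/(n+2)$ respectively. Hence there is a unitary $z$, equal to $1$ on $W^\perp$ and with $\|z-1\|\le\pi/n$, such that the eigenvalues of $z(1\oplus y''V)$ on $W$ are all the $(n+2)$nd roots of unity. This operator then permutes some orthonormal basis $d_0,\dots,d_{n+1}$ of $W$ cyclically.

Put $y_2=1+\chi'\big(z(1\oplus y'')-1\big)$ and $y=y_2y_1$. Then $\|y-1\|\le2\pi/n$. The three sequences $(e_j-t_jt_j^*)$, $(\chi'[a_j])$, and $(\chi'[d_j])$ are $(\Ad y\circ\sigma)$-towers of heights $2n+2$, $n+1$, and $n+2$, and their projections add up to $1$.
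\end{proof}

\section{Approximately inner endomorphisms of graph $C^*$-algebras}\label{unique-sec}

Let $G$ be a finite graph. Suppose that a $C^*$-algebra $B$ contains orthogonal projections $\{P_v:v\in G^0\}$ and partial isometries $\{S_e:e\in G^1\}$ with $S_e^*S_f=\delta_{e,f}P_{r(e)}$ and $P_{s(e)}S_e=S_e$. We do not assume \eqref{CK}. Let $D=\bigoplus_vP_vBP_v$, with unit $1=\sum_vP_v$, and define
\begin{equation}\label{lambda}
\Lambda(x)=\sum_{e\in G^1}S_exS_e^*,\qquad\lambda(x)=1+\Lambda(x-1).
\end{equation}
Then $\Lambda$ is an endomorphism of $D$, possibly nonunital, and $\lambda$ is a contractive endomorphism of the group $U_0(D)$. Given $u\in U_0(D)$, we look for $w\in U_0(D)$ such that $w^*u\lambda(w)$ is close to $1$.

\subsection{Primitive graphs}
In this subsection $G$ is primitive and is not a single loop. We have no bound on the lengths of paths in $U_0(D)$, but a bound appears after we apply a power of $\lambda$. The cancellation trick in the proof is familiar from the study of exponential length; see \cite{Phi2}.

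\begin{lemma}\label{length}
There is $k_0$ such that for all $k\ge k_0$ and all $x\in U_0(D)$, the unitary $\lambda^k(x)$ is joined to $1$ by a path in $U(D)$ of length at most $10$.
\end{lemma}

\begin{proof}
Choose $k_0$ so that for $k\ge k_0$ each vertex $v$ is the base of two distinct closed paths $\gamma,\delta$ of length $k$. We work in one summand $P_vBP_v$ at a time. Recall that for any unitary $y$, the usual rotation joins $\diag(y^*,y)$ to $1$ by a path of length at most $\pi$.

The $v$-component of $\lambda^k(x)$ has $S_\gamma x_vS_\gamma^*$ and $S_\delta x_vS_\delta^*$ as direct summands, and $\diag(x_v,x_v)=\diag(x_v^2,1)\diag(x_v^*,x_v)$. So a path of length at most $\pi$ joins this component to $y_0+S_\delta S_\delta^*$, where $p=P_v-S_\delta S_\delta^*$ and $y_0\in U_0(pBp)$. Given $\eta>0$, choose unitaries $y_1,\dots,y_m=p$ in $pBp$ with $\|y_j-y_{j-1}\|<\eta$.

The elements $S_\delta S_\gamma^jS_\delta$, $j\ge0$, are isometries of $P_vBP_v$ with orthogonal ranges under $S_\delta S_\delta^*$. We may therefore work in a corner isomorphic to $M_{2m+1}(pBp)$, in which our unitary is $\diag(y_0,p,\dots,p)$. A path of length at most $\pi$ joins it to $\diag(y_0,y_1^*,y_1,\dots,y_m^*,y_m)$. This is within $\eta$ of $\diag(y_0,y_0^*,\dots,y_{m-1},y_{m-1}^*,p)$, which is joined to the identity by a path of length at most $\pi$. Since $3\pi<10$, a small $\eta$ gives the result.
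\end{proof}

\begin{proposition}\label{primitive-case}
For every $u\in U_0(D)$ and $\varepsilon>0$ there is $w\in U_0(D)$ with $\|w^*u\lambda(w)-1\|<\varepsilon$.
\end{proposition}

\begin{proof}
Choose $n$ with $(10+4\pi)/n<\varepsilon$. Take $y$ and towers $(e_{i,j})_{1\le j\le N_i}$ from Proposition~\ref{towers}, and put $\beta=\Ad y\circ\sigma$ and $l=k_0+\max_iN_i$. Let $u_0=1$ and $u_j=u\lambda(u)\cdots\lambda^{j-1}(u)$, so that
\begin{equation}\label{cocycle}
u\lambda(u_j)=u_{j+1}=u_j\lambda^j(u).
\end{equation}
By Lemma~\ref{length} there are $z_{i,j}\in U_0(D)$, $0\le j\le N_i$, with $z_{i,0}=1$, $z_{i,N_i}=\lambda^{l-N_i}(u_{N_i}^*)$, and $\|z_{i,j}-z_{i,j-1}\|\le10/n$. The unitaries $x_{i,j}=\lambda^l(u_j)\lambda^j(z_{i,j})$ then satisfy
\[
x_{i,0}=x_{i,N_i}=1,\qquad\|x_{i,j}-\lambda^l(u)\lambda(x_{i,j-1})\|\le10/n .
\]

After translating by a power of $\sigma$, we may assume that $y$ and all the $e_{i,j}$ and $\sigma(e_{i,j})$ lie in $\F_{[1,k]}$ for some $k$. In $U_0(\F_{[1,k]}\otimes D)$ define
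\[
X=\sum_{i,j}e_{i,j}\otimes x_{i,j},\qquad Y=\sum_{i,j}\sigma(e_{i,j})\otimes\lambda(x_{i,j}).
\]
Because the $e_{i,j}$ add up to $1$, we have $\sum_i\beta(e_{i,N_i})=\sum_ie_{i,1}$. Since $x_{i,0}=x_{i,N_i}=1$, it follows that $(y\otimes1)Y(y\otimes1)^*=\sum_{i,j}e_{i,j}\otimes\lambda(x_{i,j-1})$. Hence
\begin{equation}\label{XY}
\|X-(1\otimes\lambda^l(u))Y\|\le10/n+2\|y-1\|<\varepsilon .
\end{equation}

We now transfer this estimate to $D$. The formula $\pi_k(e_{\gamma,\delta})=S_\gamma S_\delta^*$ defines a homomorphism $\pi_k:\F_{[1,k]}\to D$ with $\pi_k(1)=\Lambda^k(1)$, and its range commutes with $\Lambda^k(D)$. So there is a homomorphism $\Pi:\F_{[1,k]}\otimes D\to D$ with $\Pi(a\otimes x)=\pi_k(a)\Lambda^k(x)$. The map $\Gamma(Z)=1+\Pi(Z-1)$ is a contractive homomorphism of unitary groups, and $\Gamma(1\otimes x)=\lambda^k(x)$. For $a\in\F_{[1,k]}$, a check on matrix units gives
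\[
\Lambda(\pi_k(a))=\pi_{k+1}(\sigma(a)),\qquad\pi_{k+1}(a)=\pi_k(a)\Lambda^{k+1}(1).
\]
Consequently
\[
\lambda(\Gamma(X))=1+\sum_{i,j}\pi_k(\sigma(e_{i,j}))\,\Lambda^{k+1}(x_{i,j}-1)=\Gamma(Y).
\]
Applying $\Gamma$ to \eqref{XY} yields $\|\Gamma(X)-\lambda^{k+l}(u)\lambda(\Gamma(X))\|<\varepsilon$. By \eqref{cocycle}, we may take $w=u_{k+l}\Gamma(X)$.
\end{proof}

\subsection{A single loop}
Now let $G$ be a single loop. Then $D$ is a unital $C^*$-algebra with an isometry $S$, and $\lambda(x)=SxS^*+1-SS^*$. No Rokhlin towers are available. Instead we perturb $S$ slightly so that vectors leak out of the support of $u$ at a definite rate. This lets us solve the linearized equation along a path from $1$ to $u$.

\begin{proposition}\label{loop-case}
Let $P=1-S^nS^{*n}$ for some $n\geq1$, and let $u\in U_0(PDP)+(1-P)$. For every $\varepsilon>0$ there is $w\in U_0(D)$ with $\|w^*u\lambda(w)-1\|<\varepsilon$.
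\end{proposition}

\begin{proof}
Choose a smooth path $u_t$ in $U(PDP)+(1-P)$ with $u_0=1$ and $u_1=u$. Write $u_t'=ih_tu_t$ with $h_t\in PDP$ self-adjoint, and let $c=\max_t\|h_t\|$. Fix $0<\delta<\min\{1,\varepsilon/3\}$, and then choose $N$ with
\[
\frac{2c}{N(1-\cos\delta)}<\frac\varepsilon3 .
\]

The elements $E_{i,j}=S^i(1-SS^*)S^{*j}$, $i,j\ge0$, are matrix units, with $P=\sum_{j<n}E_{j,j}$ and $SE_{i,j}=E_{i+1,j}$. Take $l>n+N$ and put
\[
W=\sum_{j=0}^{n-1}E_{(j+1)l,\,j},\qquad y=\exp\big(\delta(W-W^*)\big),\qquad V_t=u_tyS .
\]
The projections $W^*W=P$ and $WW^*$ are orthogonal, and $y$ is a rotation through the angle $\delta$ between them. In particular, $\|y-1\|\le\delta$ and $Py=(\cos\delta)P-(\sin\delta)W^*$. Each $V_t$ is an isometry. We claim that
\begin{equation}\label{decay}
\|PV_t^jP\|\le(\cos\delta)^j\qquad(0\le j\le N).
\end{equation}

To see this, let $Z_j$ be the sum of the $E_{i,i}$ with
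\[
i\in\{n,l,2l,\dots,nl\}+\{0,\dots,j-1\},
\]
so that $Z_0=0$. Then $V_tP=(P+Z_1)V_tP$. For $j\le N$, the range of $SZ_j$ is orthogonal to $P$ and to $WW^*$, because $l>n+N$. Hence $V_tZ_j=SZ_j=Z_{j+1}V_tZ_j$. By induction, $V_t^jP=(P+Z_j)V_t^jP$, and so $PV_t^{j+1}P=(PV_tP)(PV_t^jP)$. Finally, $W^*SP=0$, and so $PV_tP=(\cos\delta)u_tPSP$. This proves \eqref{decay}.

The norm of $\sum_{j<N}V_t^jPV_t^{*j}$ equals the norm of the matrix $(PV_t^{*i}V_t^jP)_{i,j<N}$. Summing over the diagonals of this matrix and using \eqref{decay}, we see that the norm is at most $2/(1-\cos\delta)$. Since $-cP\le h_t\le cP$, the average
\[
\bar h_t=\frac1N\sum_{j=0}^{N-1}V_t^jh_tV_t^{*j}
\]
has norm less than $\varepsilon/3$. The self-adjoint element
\[
k_t=\sum_{j=0}^{N-1}\Big(1-\frac{j+1}N\Big)V_t^jh_tV_t^{*j}
\]
satisfies $k_t-V_tk_tV_t^*=h_t-\bar h_t$. Let $w_t\in U_0(D)$ solve $w_t'=ik_tw_t$ with $w_0=1$. Then $\lambda(w_t)'=iSk_tS^*\lambda(w_t)$, and therefore
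\begin{align*}
\frac d{dt}\big(w_t^*u_ty\lambda(w_t)\big)
&=iw_t^*\big(-k_t+h_t+V_tk_tV_t^*\big)u_ty\lambda(w_t)\\
&=iw_t^*\bar h_tu_ty\lambda(w_t).
\end{align*}
Integration gives $\|w_1^*uy\lambda(w_1)-y\|<\varepsilon/3$. Since $\|y-1\|<\varepsilon/3$, we may take $w=w_1$.
\end{proof}

\subsection{The uniqueness theorem}
Let $E$ be a regular graph and let $A=C^*(E)$. A family $u=(u_v)_{v\in E^0}$ of unitaries $u_v\in p_vAp_v$ determines an endomorphism $\alpha_u$ of $A$ by
\[
\alpha_u(p_v)=p_v,\qquad\alpha_u(s_e)=u_{s(e)}s_e .
\]

\begin{theorem}\label{uniqueness}
Suppose that $u_v\in U_0(p_vAp_v)$ for every vertex $v$, and that $\alpha_u(s_\mu)-s_\mu\in I_\mu^-$ for every isolated cycle $\mu$. Then $\alpha_u$ is approximately inner.
\end{theorem}

\begin{proof}
Let $C\subseteq E^0$ be finite, and let $w_v\in U_0(p_vAp_v)$, with $w_v=p_v$ for $v\notin C$. The unitary $W=1+\sum_v(w_v-p_v)$ satisfies $\Ad W^*\circ\alpha_u=\alpha_{u'}$, where
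\begin{equation}\label{move}
u_v'=w_v^*u_v\sum_{s(e)=v}s_ew_{r(e)}s_e^* .
\end{equation}
We call the passage from $u$ to $u'$ a \emph{move on $C$}. A move preserves the first hypothesis, since each factor in \eqref{move} lies in $U_0(p_vAp_v)$. It preserves the second, since the corner in Lemma~\ref{cycle-lem}(2) is commutative. It changes $u_v$ only if $v$ lies in $C$ or emits an edge into $C$. It suffices to show that, given a finite set $X\subseteq E^0$ and $\varepsilon>0$, finitely many moves achieve $\|u_v-p_v\|<\varepsilon$ for all $v\in X$.

Partition $X$ into its nonempty intersections $C_1,\dots,C_m$ with the strongly connected components of $E$. Number them so that there is no path from $C_i$ to $C_j$ when $i<j$. After enlarging each $C_j$ by finitely many vertices of its component, we may assume that it is of one of three types: a single vertex lying on no cycle; the vertex set of an isolated cycle; or a set whose induced subgraph is strongly connected and properly contains a cycle. A move on $C_j$ does not change $u$ on $C_1\cup\dots\cup C_{j-1}$. We may therefore treat the sets in order, and we need only show that moves on a single such set $C$ achieve $\|u_v-p_v\|<\varepsilon$ for $v\in C$. If $C=\{v\}$ and $v$ lies on no cycle, take $w_v=u_v$.

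Otherwise, let $d$ be the period of the subgraph induced on $C$. Let $C^0,\dots,C^{d-1}$ be its cyclic classes, so that its edges lead from $C^i$ to $C^{i+1}$, with indices modulo $d$. For an isolated cycle, let $C^0$ consist of the base point. Any choice of $w$ on $C^0$ extends to $C^{d-1},\dots,C^1$, in that order, by the rule
\[
w_v=u_v\sum_{s(e)=v}s_ew_{r(e)}s_e^* ,
\]
and the resulting move has $u'_v=p_v$ for $v\in C\setminus C^0$. After one such move we may assume that $u_v=p_v$ on $C\setminus C^0$.

Let $G$ be the graph with vertex set $C^0$ whose edges are the paths $\gamma$ of length $d$ that start in $C^0$ and stay in $C$. It is primitive, and it is a single loop exactly when $C$ is the vertex set of an isolated cycle. Define $D$ and $\lambda$ as in \eqref{lambda}, using the projections $p_v$ and the partial isometries $s_\gamma$, and put $\bar u=\sum_{v\in C^0}u_v$. A further move of the kind just described, starting from $w\in U_0(D)$, keeps $u_v=p_v$ on $C\setminus C^0$ and replaces $\bar u$ by $w^*\bar u\lambda(w)$.

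\smallskip
\noindent\textsc{Case I:} $G$ is not a single loop. Proposition~\ref{primitive-case} provides the required $w$.

\smallskip
\noindent\textsc{Case II:} $C$ is the vertex set of an isolated cycle $\mu$ with base point $v$. Here $D=p_vAp_v$ and $\alpha_u(s_\mu)=\bar us_\mu$. Since $s_\mu$ is unitary modulo $p_vI_\mu^-p_v$, the second hypothesis gives $\bar u-p_v\in p_vI_\mu^-p_v$. By Lemma~\ref{cycle-lem}(3), $\bar u$ can be approximated arbitrarily well by unitaries $x+(p_v-P)$, with $P=p_v-s_\mu^ns_\mu^{*n}$ and $x\in U(PAP)$. For a close approximation we have $[x]=[\bar u]=0$ in $K_1(A)$, and so $x\in U_0(PAP)$ by Lemma~\ref{K1-inj}. Now Proposition~\ref{loop-case} provides the required $w$.
\end{proof}

\section{Isomorphisms of stable graph $C^*$-algebras}\label{lift-sec}

We use Elliott's intertwining argument in the following form \cite[Corollary~2.3.4]{Ror3}. If $\phi:A\to B$ and $\psi:B\to A$ are homomorphisms between separable $C^*$-algebras, and $\psi\phi$ and $\phi\psi$ are approximately inner, then $\phi$ is approximately unitarily equivalent to an isomorphism.

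\begin{theorem}\label{lifting}
Let $E$ and $F$ be regular graphs such that $A=C^*(E)$ and $B=C^*(F)$ are stable. For every chain equivalence $f:E\to F$ there is an isomorphism $\Phi:A\to B$ with $\V(\Phi)=f_*$.
\end{theorem}

\begin{proof}
Let $g$ be a homotopy inverse of $f$.

\smallskip
\noindent\textsc{Step 1:} \emph{We realize $f$ and $g$ by homomorphisms.} Since $B$ is stable, it contains mutually orthogonal projections $P_v$, $v\in E^0$, with isomorphisms $m_v:P_v\to p_{f_0v}$. By Proposition~\ref{arrows} there are isomorphisms $x_v:p_{f_0v}\to p_{f_0Tv}$ of index $f_1v$. Write the isomorphism
\[
m_{Tv}^{-1}x_vm_v:P_v\longrightarrow\bigoplus_{s(e)=v}P_{r(e)}
\]
as a column $(S_e^*)_{s(e)=v}$. Then $\{P_v,S_e\}$ is a Cuntz--Krieger $E$-family. It defines a homomorphism $\phi:A\to B$ with which $f$ is associated. In the same way we obtain $\psi:B\to A$ with which $g$ is associated.

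\smallskip
\noindent\textsc{Step 2:} \emph{We put $\alpha=\psi\phi$ in a normal form.} As in the proof of Theorem~\ref{invariance}, $k=gf$ is associated with $\alpha$ through some marking. Let $h$ be a homotopy from $k$ to the identity. Compose the marking with isomorphisms $p_{k_0v}\to p_v$ of index $hv$, which exist by Proposition~\ref{arrows}. This gives isomorphisms $z_v:\alpha(p_v)\to p_v$ such that
\[
\ind\big(z_{Tv}\alpha(c_v)z_v^*\big)=hTv+k_1v-hv=v=\ind c_v .
\]
So the unitary $u_v=z_v\alpha(c_v)^*z_{Tv}^*c_v$ of $p_vAp_v$ has index zero. By Lemmas~\ref{index-kernel} and~\ref{K1-inj}, $u_v\in U_0(p_vAp_v)$. By construction,
\begin{equation}\label{normal-form}
z_v\alpha(p_v)z_v^*=\alpha_u(p_v),\qquad z_{s(e)}\alpha(s_e)z_{r(e)}^*=\alpha_u(s_e).
\end{equation}
In a stable $C^*$-algebra, equivalent projections are unitarily equivalent. Hence every finite sum of distinct $z_v$ extends to a unitary in the unitization of $A$. It follows that $\alpha$ is approximately unitarily equivalent to $\alpha_u$. The same argument applies to $\phi\psi$.

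\smallskip
\noindent\textsc{Step 3:} \emph{We match the isolated cycles.} The maps $\V(\phi)=f_*$ and $\V(\psi)=g_*$ are mutually inverse. So $\phi$ and $\psi$ induce mutually inverse isomorphisms between the lattices of gauge-invariant ideals. Let $\mu$ be an isolated cycle of $E$ with base point $v$, and let $I$ and $I^-$ be the ideals of $B$ that correspond to $I_\mu$ and $I_\mu^-$. Then $I^-$ is the largest gauge-invariant ideal properly contained in $I$. The maps $\phi$ and $\Ad z_v\circ\psi$ induce unital homomorphisms
\[
C(\T)=p_v(I_\mu/I_\mu^-)p_v\longrightarrow P_v(I/I^-)P_v\longrightarrow p_v(I_\mu/I_\mu^-)p_v=C(\T).
\]
By \eqref{normal-form}, their composite is induced by $\alpha_u$. Since each unitary in the family $u$ is connected to the identity, the composite sends $s_\mu$ to a function of winding number $1$. The middle algebra therefore has a character and is different from $\C$, so it is not simple.

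By Lemmas~\ref{subquotient-lem} and~\ref{cycle-lem}, it follows that $I=I_\nu$ and $I^-=I_\nu^-$ for a unique isolated cycle $\nu$ of $F$. By symmetry, $\mu\mapsto\nu$ is a bijection between the isolated cycles of $E$ and those of $F$.

\smallskip
\noindent\textsc{Step 4:} \emph{We correct $\phi$ and $\psi$ on the isolated cycles.} The algebras $I_\mu/I_\mu^-$ and $I_\nu/I_\nu^-$ are stable. By \cite{Bro} we may identify each with $C(\T,\K)$, in such a way that $s_\mu$ and $s_\nu$ become the identity function of $\T$ times a constant rank one projection. The image of $P_v$ has rank one, because its corner has a character. All rank one projections in $C(\T,\K)$ are equivalent. Hence there is a continuous map $\phi_\mu:\T\to\T$ such that the homomorphism $\bar\phi$ induced by $\phi$ satisfies
\[
\bar\phi(ap)=(a\circ\phi_\mu)\,\bar\phi(p)
\]
for every $a\in C(\T)$ and every rank one projection $p$. Similarly, $\psi$ gives a map $\psi_\nu:\T\to\T$. The image of $\alpha_u(s_\mu)$ in $p_v(I_\mu/I_\mu^-)p_v=C(\T)$ is then $\phi_\mu\circ\psi_\nu$. This has degree $1$, so $\phi_\mu$ and $\psi_\nu$ have the same degree $d\in\{1,-1\}$.

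Choose a real-valued function $a\in C(\T)$ with $e^{ia(\zeta)}\phi_\mu(\zeta)=\zeta^d$ for all $\zeta\in\T$, and lift it to a self-adjoint element $b\in P_vBP_v$. Replace $S_e$ by $e^{ib}S_e$ for every edge $e$ with $s(e)=v$. Distinct isolated cycles have no vertex in common, so we may do this for all $\mu$ at once. The new homomorphism $\phi$ has the same values on vertices, and $f$ is still associated with it, since the index is a homotopy invariant. It satisfies $\phi_\mu(\zeta)=\zeta^d$ for each $\mu$. Modify $\psi$ in the same way. Then $\phi_\mu\circ\psi_\nu$ and $\psi_\nu\circ\phi_\mu$ are the identity map of $\T$ for every matched pair $\mu,\nu$.

\smallskip
Now repeat Step~2 for the modified homomorphisms. The resulting family $u$ satisfies both hypotheses of Theorem~\ref{uniqueness}, so $\psi\phi$ is approximately inner. By symmetry, so is $\phi\psi$. Elliott's argument gives an isomorphism $\Phi$ approximately unitarily equivalent to $\phi$, and $\V(\Phi)=\V(\phi)=f_*$.
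\end{proof}

In view of Remark~\ref{regularize}, the next result classifies all graph $C^*$-algebras up to stable isomorphism.

\begin{corollary}\label{classification}
For regular graphs $E$ and $F$, the following are equivalent:
\begin{enumerate}
\item $C^*(E)\otimes\K\cong C^*(F)\otimes\K$ (as $*$-algebras);
\item $C^*(E)\otimes\K$ and $C^*(F)\otimes\K$ are homotopy equivalent;
\item $E$ and $F$ are chain equivalent.
\end{enumerate}
\end{corollary}

\begin{proof}
By Remark~\ref{regularize} and Theorem~\ref{invariance}, $E$ is chain equivalent to $\widetilde E$, and $F$ to $\widetilde F$. So we may assume that both $C^*$-algebras are stable. Then $(1)\Rightarrow(2)$ is trivial, $(2)\Rightarrow(3)$ is Theorem~\ref{invariance}, and $(3)\Rightarrow(1)$ is Theorem~\ref{lifting}.
\end{proof}

\section{The Isomorphism and Morita Equivalence Conjectures}\label{conj-sec}

We now return to arbitrary graphs. To pass from stable isomorphism to isomorphism we use the control of $\V(\Phi)$ in Theorem~\ref{lifting}, together with the following standard observation.

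\begin{lemma}\label{corners}
Let $(p_i)$ and $(q_i)$ be two sequences of mutually orthogonal projections in a $C^*$-algebra $B$, with $[p_i]=[q_i]$ in $\V(B)$ for all $i$. Then the hereditary subalgebras generated by the two sequences are isomorphic.
\end{lemma}

\begin{proof}
Choose isomorphisms $x_i:p_i\to q_i$. Conjugation by $x_1+\dots+x_n$ is an isomorphism between the corners determined by $p_1+\dots+p_n$ and by $q_1+\dots+q_n$. These maps are compatible as $n$ increases, and they extend to the closures of the unions.
\end{proof}

\begin{theorem}\label{main}
Let $E$ and $F$ be graphs, and let $K$ and $K'$ be fields.
\begin{enumerate}
\item If $L_K(E)$ is Morita equivalent to $L_{K'}(F)$, then $C^*(E)$ is strongly Morita equivalent to $C^*(F)$.
\item If $L_K(E)\cong L_{K'}(F)$ (as rings), then $C^*(E)\cong C^*(F)$ (as $*$-algebras).
\end{enumerate}
\end{theorem}

\begin{proof}
In either case, Remark~\ref{regularize} gives an additive equivalence
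\[
\Theta:\PP(L_K(\widetilde E))\longrightarrow\PP(L_{K'}(\widetilde F)).
\]
By Theorems~\ref{invariance} and~\ref{lifting}, there is an isomorphism $\Phi:C^*(\widetilde E)\to C^*(\widetilde F)$ that induces the same map $M_{\widetilde E}\to M_{\widetilde F}$ as $\Theta$. In particular $C^*(E)\otimes\K\cong C^*(F)\otimes\K$, which proves (1).

For (2), let $\Theta$ come from a ring isomorphism $\theta:L_K(E)\to L_{K'}(F)$. Finite sums of distinct vertices are local units. So we can choose increasing sequences $(e_i)$ and $(f_i)$ of such sums, exhausting $E^0$ and $F^0$ respectively, with
\[
\theta(e_1)\le f_1\le\theta(e_2)\le f_2\le\cdots
\]
as idempotents. (The sequences are eventually constant in the unital case.) Put $e_0=f_0=0$, and in $M_{\widetilde F}$ define $x_i=[\theta(e_i)-f_{i-1}]$ and $y_i=[f_i-\theta(e_i)]$, so that $y_0=0$. Now regard the same sums of vertices as projections in the $C^*$-algebras. In $\V(C^*(\widetilde F))$ we have
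\[
[\Phi(e_i-e_{i-1})]=y_{i-1}+x_i,\qquad[f_i-f_{i-1}]=x_i+y_i .
\]
Split each of these projections into two orthogonal projections with the indicated classes. This shows that the hereditary subalgebras $\Phi(C^*(E))$ and $C^*(F)$ of $C^*(\widetilde F)$ are each generated by a sequence of orthogonal projections with classes $x_1,y_1,x_2,y_2,\dots$. They are isomorphic by Lemma~\ref{corners}.
\end{proof}

Taking $K=K'=\C$ gives the Morita Equivalence Conjecture and the Isomorphism Conjecture of \cite{AT}, and with them Conjecture~2 of \cite[\S5]{AT}. The same method gives a rigidity theorem that makes no reference to Leavitt path algebras.

\begin{theorem}\label{rigidity}
Let $E$ and $F$ be graphs. If $A=C^*(E)$ and $B=C^*(F)$ are homotopy equivalent, then $A\cong B$ (as $*$-algebras).
\end{theorem}

\begin{proof}
Let $\phi:A\to B$ and $\psi:B\to A$ be homotopy inverses. Apply Remark~\ref{regularize} and Theorems~\ref{invariance} and~\ref{lifting} to $\phi\otimes\mathrm{id}_\K$. We obtain an isomorphism $\Phi:A\otimes\K\to B\otimes\K$ with $\V(\Phi)=\V(\phi)$. By Lemma~\ref{corners}, it is enough to find increasing approximate units of projections $(e_i)$ for $A$ and $(f_i)$ for $B$, starting from $e_0=f_0=0$, such that
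\begin{equation}\label{steps}
\V(\phi)[e_{i+1}-e_i]=[f_{i+1}-f_i]\qquad\text{for all }i .
\end{equation}

We construct them so that $\phi(e_i)$ is homotopic to $f_i$ through projections, or equivalently, so that $\psi(f_i)$ is homotopic to $e_i$. Suppose that this holds for some even $i$. Since $A$ has an approximate unit of projections, a small unitary perturbation of one of its members gives a projection $e_{i+1}\ge e_i$ that acts as a unit, to any prescribed accuracy, on any prescribed finite set. Choose a unitary $U$ connected to $1$ in the unitization of $B$ with $U\phi(e_i)U^*=f_i$, and put $f_{i+1}=U\phi(e_{i+1})U^*$. Then $f_{i+1}\ge f_i$, the projection $f_{i+1}$ is homotopic to $\phi(e_{i+1})$, and \eqref{steps} holds. For odd $i$, exchange the roles of $A$ and $B$, and use $\V(\psi)=\V(\phi)^{-1}$. Since $A$ and $B$ are separable, the choices can be made so that both sequences are approximate units.
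\end{proof}

\section{Failure of the converses}\label{converse-sec}

Abrams and Tomforde prove the converse of the Isomorphism Conjecture for acyclic graphs and for certain finite graphs, and they observe that no counterexample was known \cite[\S10]{AT}. We finish with a counterexample in which the graphs are regular and the algebras are simple. Let $R_2$ be the graph with one vertex and two loops.

\begin{example}\label{example}
Let $F^0=\{v_i:i\in\Z\}$. Define endomorphisms $X$ and $Y$ of $\Z F^0$ as follows. For even $i$, put $Xv_i=v_{i-1}+v_{i+1}$ and $Yv_i=0$. For odd $i$, put $Xv_i=0$ and $Yv_i=v_{i-1}+v_{i+1}$. Let $F$ be the graph for which
\[
T=1+(1+X)(1+Y).
\]
Then $F$ is regular and strongly connected, and there are at least two loops at each vertex. Since $X^2=Y^2=0$, the map $\partial=-(1+X)(1+Y)$ is invertible.
\end{example}

\begin{proposition}
Let $E=\widetilde{R_2}$, and let $F$ be the graph of Example~\ref{example}. Then $C^*(E)\cong C^*(F)$ (as $*$-algebras), but $L_K(E)$ and $L_K(F)$ are not Morita equivalent for any field $K$.
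\end{proposition}

\begin{proof}
The algebra $C^*(F)$ is nonunital, separable, nuclear, purely infinite, and simple, and it satisfies the UCT. Its $K$-groups vanish because $\partial$ is invertible. By the Kirchberg--Phillips theorem \cite[Theorem~4.2.4]{Phi}, $C^*(F)\cong\mathcal O_2\otimes\K\cong C^*(E)$. In particular, $M_F$ has exactly one nonzero element.

Suppose that $L_K(F)$ is Morita equivalent to $L_K(E)$, and hence to $L_K(R_2)$. Fix $v\in F^0$. All nonzero objects of $\PP(L_K(F))$ are isomorphic, so the ring $L_K(R_2)$ is isomorphic to $\Gamma=p_vL_K(F)p_v$. Thus $\Gamma$ is simple and is finitely generated over its center. The center is a field, and by Lemma~\ref{scalars} each of its elements is a root of a polynomial that splits over $K$. So the center is $Kp_v$, and $\Gamma$ is a finitely generated $K$-algebra.

It follows that $\Gamma\subseteq L_K(G)$ for some finite complete subgraph $G$ of $F$ containing $v$. Since $F$ is infinite and strongly connected, some path $\gamma$ in $G$ leads from $v$ to a sink $w$ of $G$. Then
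\[
p_wL_K(F)p_w=s_\gamma^*\Gamma s_\gamma\subseteq p_wL_K(G)p_w=Kp_w .
\]
This is impossible, because $F$ has a loop at $w$.
\end{proof}

\begin{remark}
The example depends on $F$ having infinitely many vertices. We do not decide the converse for finite graphs, which contains the algebraic Kirchberg--Phillips question (see \cite{CH}). Nor do we decide Conjecture~1 of \cite[\S5]{AT}, which asks whether complex Leavitt path algebras that are isomorphic as algebras must be isomorphic as $*$-algebras. The isomorphisms of Theorem~\ref{main} are obtained as limits, and there is no reason for them to preserve the dense subalgebras.
\end{remark}

\end{document}
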